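# Tilting and discretization methods for the degeneracy of additive martingales

Claude

*Autonomous unpublished manuscript*

**Summary.** An additive martingale records the total mass of a system of particles which split independently, mass being conserved only on average. By the tilting method of Lyons, Pemantle and Peres, such a martingale converges in mean as soon as a certain series along the tagged line of descent is finite. We prove that this condition is also necessary, for every branching process, with no assumption on the types, the environment or the moments. This yields in particular an explicit Kesten–Stigum criterion for all Galton–Watson processes in varying environment with finite means.

We then turn to Kahane's problem of deciding which part of a given measure survives the action of a multiplicative chaos. We solve it for cascades with arbitrary independent weights and, after a discretization of space, for log-correlated Gaussian chaos in any dimension. In the Gaussian case the answer is an explicit series built from the masses of small balls.

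**A.M.S. Classification.** 60 J 80, 60 G 57, 60 G 42.

## 1 Introduction

Consider a unit mass which breaks into random pieces. Each piece then breaks independently of the others, according to a law which may depend on the piece, and so on. Suppose that every dislocation preserves the mass in expectation. The total mass $M_n$ of the $n$-th generation is then a nonnegative martingale, and one wants to know whether its limit has mean one, vanishes, or lies in between. When all particles obey the same law up to scaling, the answer is given by the theorems of Kesten and Stigum [21], Kahane and Peyrière [18] and Biggins [8]; see Alsmeyer and Iksanov [2] for the final form. Our purpose is to answer the question without any homogeneity.

The standard approach is that of Lyons, Pemantle and Peres [24]; see also Waymire and Williams [27]. One tags a line of descent and tilts the probability by the tagged mass. Under the tilted law, the conditional mean of $M_n$ given the tagged line is the sum $D_n$ of the tagged mass and of all the masses which have been detached from it. This gives two tests. If $D_n$ stays bounded, the martingale converges in mean. If the individual terms of $D_n$ are unbounded, the martingale tends to zero. Neither applies when the terms are small and their sum diverges.

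Such a gap separates the sufficient from the necessary conditions in the general theory of Biggins and Kyprianou [9]. It has been closed under recurrence assumptions on the types (Olofsson [26], André and Duchamps [3]). To my knowledge it has remained open even for Galton–Watson processes in varying environment, where the results of Goettge [15], D'Souza and Biggins [10], Lyons [23] and Kersting [20] require growth or regularity conditions on the offspring laws.

In the first part of this work we show that the first test is always exact: the mean of the limit equals the tilted probability that $D_n$ stays bounded. The proof rests on a maximal inequality which controls these sums along all lines of descent at once. It is obtained by performing the dislocations one at a time, first from left to right and then from right to left. Related explorations have served other purposes. Benjamini, Pemantle and Peres [5] scan a tree from left to right to recover Lyons' capacity estimate for percolation, and Addario-Berry, Devroye and Janson [1] use both depth-first orders to bound the height of conditioned trees.

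The second part concerns multiplicative chaos. Kahane [16, 17] showed that any measure splits into a part whose mean is preserved by the chaos and a part which is destroyed, and the problem of identifying these parts goes back to his papers. The local dimension decides the matter when it is strictly above or below a threshold; see [16] and Berestycki [6] for Gaussian chaos, and Barral and Jin [4] for cascades. At the threshold, answers are known for special measures, such as Lebesgue measure and the Gibbs measures of [4]. For arbitrary measures, the only complete answer I know concerns weights with a single non-zero value (Fan [14], Lyons [23]).

We obtain the decomposition for arbitrary measures and arbitrary independent weights, and then for log-correlated Gaussian fields. The strategy is borrowed from the study of homogeneous fragmentations by Bertoin and Rouault [7]: follow the block of a sampled point in a family of nested partitions, tilt the law along that block, and reach the continuous model through a discrete one.

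## 2 Probability tilting for general branching processes

We first describe the setting and recall the tilted law. We then prove the maximal inequality, deduce the general criterion, and specialize it to varying environments.

### 2.1 Notation and definitions

Let $\mathbb N=\{1,2,\ldots\}$. Particles are labelled by $\mathcal U=\bigcup_{n\ge0}\mathbb N^n$, with root $\varnothing$. For $u\in\mathcal U$ we write $|u|$ for its generation, $u_k$ for its ancestor in generation $k\le|u|$, and $ui$, $i\in\mathbb N$, for its children. Two distinct particles with the same parent are *siblings*.

Each particle has a type $\zeta_u$ in some measurable space $S$, and $\zeta_\varnothing=z_0$ is fixed. We are given a Markov kernel $\Gamma$ from $S$ to $S^{\mathbb N}$. Let $\mathcal F_n$ be generated by the types up to generation $n$. Under $\mathbb P$, conditionally on $\mathcal F_n$, the *families* $(\zeta_{ui})_{i\in\mathbb N}$, $|u|=n$, are independent with laws $\Gamma(\zeta_u,\cdot)$. We are also given a measurable function $h:S\to[0,\infty)$ such that $h(z_0)=1$ and

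$$\int\sum_{i}h(z_i)\,\Gamma(z,d\mathbf z)=h(z),\qquad z\in S. \tag{1}$$

The *mass* of $u$ is $m(u)=h(\zeta_u)$. Finite families are completed with particles of zero mass. A type may record the generation, a position, an environment or the whole ancestral history, so no homogeneity is implied.

The *additive martingale* is
$$M_n=\sum_{|u|=n}m(u).$$
For $n\ge|u|$, let $M_n(u)$ be the same sum restricted to the descendants of $u$. These nonnegative martingales have $\mathbb P$-a.s. limits $M_\infty$ and $M_\infty(u)$. We also set

$$\Delta(u)=\sum_{v\text{ sibling of }u}m(v),\qquad D(u)=m(u)+\sum_{k=1}^{|u|}\Delta(u_k).$$

The *tilted law* $\mathbb Q$ governs the types together with a tagged line of descent $\xi_0=\varnothing,\xi_1,\ldots$ Untagged particles reproduce as under $\mathbb P$. A tagged particle of type $z$ has family $\mathbf z$ and passes the tag to its $i$-th child with probability $h(z_i)\Gamma(z,d\mathbf z)/h(z)$. We use the letter $\mathbb Q$ for expectations as well. By induction on $n$,

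$$\mathbb Q(A\cap\{\xi_n=u\})=\mathbb E\big(m(u)\mathbf 1_A\big),\qquad A\in\mathcal F_n,\ |u|=n. \tag{2}$$

Hence $\mathbb Q$ has density $M_n$ on $\mathcal F_n$, and $\mathbb Q(\mathbf 1_A/M_n)=\mathbb P(A\cap\{M_n>0\})$ for $A\in\mathcal F_n$. It follows that $1/M_n$ is a $\mathbb Q$-supermartingale, so $M_n$ converges $\mathbb Q$-a.s. in $(0,\infty]$.

Write $D_n=D(\xi_n)$, and let $\mathcal G$ be generated by the tagged line and the families of the tagged particles. Given $\mathcal G$, the descendants of each sibling of a tagged particle evolve as under $\mathbb P$. So (1) gives the classical identity

$$\mathbb Q(M_n\mid\mathcal G)=D_n. \tag{3}$$

### 2.2 A maximal inequality

The following estimate holds under the original law. Note that the supremum runs over all particles.

**Proposition 1.** *Let $D_n^*=\sup_{|u|\le n}D(u)$. For all $n\geq1$, $\lambda>0$ and $p>1$,*

$$\mathbb P(D_n^*>\lambda)\le\frac4\lambda\qquad\text{and}\qquad\|D_n^*\|_p\le\frac{2p}{p-1}\,\|M_n\|_p .$$

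**Proof:** Fix $K\in\mathbb N$ and list the finite set $V=\bigcup_{k<n}\{1,\ldots,K\}^k$ in lexicographic order, as $u^1=\varnothing,u^2,\ldots,u^J$. This list is deterministic, and every particle comes after its ancestors.

Let $\mathcal H_j$ be generated by the families of $u^1,\ldots,u^j$. Let $F_j$ be the set of children of $u^1,\ldots,u^j$ which are not themselves among $u^1,\ldots,u^j$. Every particle of generation $n$ has exactly one ancestor in $F_j$, possibly itself. Given $\mathcal H_j$, the descendants of $v\in F_j$ form a branching process started from the type $\zeta_v$. Therefore (1) yields

$$R_j:=\sum_{v\in F_j}m(v)=\mathbb E(M_n\mid\mathcal H_j),\qquad 1\le j\le J.$$

Now list $V$ in the mirror order, in which ancestors still come first but the letters are ranked $K,K-1,\ldots,1$. This gives sets $F'_j$ and a second martingale $R'_j$, also closed by $M_n$.

Let $w$ be a child of some $u\in V$, and let $j$ and $j'$ be the ranks of $u$ in the two lists. By definition, $D(w)$ is the total mass of the children of $u$ and of the siblings of $u_1,\ldots,u_{|u|}$. The children of $u$ belong to $F_j$. So does a sibling of $u_k$ whose last letter is larger than that of $u_k$: its parent precedes $u$, and it either follows $u$ or is not in $V$. For the same reason, a sibling of $u_k$ with a smaller last letter belongs to $F'_{j'}$. Hence

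$$D(w)\le R_j+R'_{j'}.$$

Put $R_0=R'_0=1=D(\varnothing)$. The supremum of $D$ over the root and the children of $V$ is then at most $\max_jR_j+\max_jR'_j$. By Doob's inequalities, each of these two maxima exceeds $\lambda/2$ with probability at most $2/\lambda$, and has $L^p$-norm at most $\frac p{p-1}\|M_n\|_p$. We conclude by monotone convergence as $K\to\infty$. $\square$

### 2.3 The criterion

We can now state the main result.

**Theorem 2.** *The three events*

$$\{\lim_nM_n<\infty\},\qquad\{\sup_nD_n<\infty\},\qquad\{\liminf_nD_n<\infty\}$$

*coincide $\mathbb Q$-a.s. Moreover, for every $u\in\mathcal U$,*

$$\mathbb E\big(M_\infty(u)\big)=\mathbb Q\big(\xi_{|u|}=u,\ \sup_nD_n<\infty\big). \tag{4}$$

*In particular, $(M_n)$ is uniformly integrable if and only if $\sup_nD_n<\infty$ $\mathbb Q$-a.s., and $M_\infty=0$ $\mathbb P$-a.s. if and only if $\sup_nD_n=\infty$ $\mathbb Q$-a.s.*

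The inclusion of the third event in the first is the argument of [24]. The new point is that the first is included in the second.

**Proof:** For $a,\lambda>0$, (2) and Proposition 1 give

$$\mathbb Q\Big(\max_{k\le n}D_k>\lambda,\ M_n\le a\Big)\le\mathbb E\big(M_n\mathbf 1_{\{M_n\le a,\ D_n^*>\lambda\}}\big)\le\frac{4a}\lambda .$$

Letting $n\to\infty$, we get $\mathbb Q(\sup_kD_k>\lambda,\ \sup_kM_k\le a)\le4a/\lambda$. Let $\lambda\to\infty$ and then $a\to\infty$. Since each $M_n$ is finite $\mathbb Q$-a.s., the first event is a.s. contained in the second. The second is contained in the third. Finally, (3) and the conditional Fatou lemma give $\mathbb Q(\lim_nM_n\mid\mathcal G)\le\liminf_nD_n$, so the third is a.s. contained in the first.

Next, let $g$ be continuous with compact support in $[0,\infty)$, and put $g(\infty)=0$. For $n\ge|u|$, (2) gives

$$\mathbb E\big(M_n(u)g(M_n)\big)=\mathbb Q\big(g(M_n)\mathbf 1_{\{\xi_{|u|}=u\}}\big).$$

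Both integrands are bounded uniformly in $n$, because $M_n(u)\le M_n$. We let $n\to\infty$, and then let $g$ increase to $1$ on $[0,\infty)$. This proves (4). The last assertion is the case $u=\varnothing$, together with Scheffé's lemma. $\square$

The criterion can be expressed through the tagged type $\eta_n=\zeta_{\xi_n}$ alone. Under $\mathbb Q$ this is a Markov chain whose kernel,
$$h(z)^{-1}\int\sum_ih(z_i)\mathbf 1_{\{z_i\in\cdot\}}\,\Gamma(z,d\mathbf z),$$
involves only first moments. For $h(z)>0$, set

$$\varphi(z)=\frac1{h(z)}\int\sum_ih(z_i)\,\min\Big(1,\sum_{j\ne i}h(z_j)\Big)\,\Gamma(z,d\mathbf z).$$

**Corollary 3.** *We have*

$$\mathbb E(M_\infty)=\mathbb Q\Big(\liminf_nh(\eta_n)<\infty\ \text{ and }\ \sum_n\varphi(\eta_n)<\infty\Big).$$

**Proof:** The third event of Theorem 2 occurs if and only if $\liminf_nh(\eta_n)<\infty$ and $\sum_n\min(1,\Delta(\xi_{n+1}))<\infty$. The conditional mean of $\min(1,\Delta(\xi_{n+1}))$ given $\mathcal F_n$ and $\xi_n$ is $\varphi(\eta_n)$. By Lévy's extension of the Borel–Cantelli lemma, a series of adapted $[0,1]$-valued variables and the series of their conditional means converge on the same event, almost surely. $\square$

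The second inequality of Proposition 1 shows that the tagged line also determines the moments, up to a universal factor.

**Corollary 4.** *For all $n\ge1$ and $1<p\le2$,*

$$\tfrac14\,\mathbb Q\big(D_n^{p-1}\big)\le\mathbb E\big(M_n^p\big)\le\mathbb Q\big(D_n^{p-1}\big).$$

**Proof:** Since $\mathbb E(M_n^p)=\mathbb Q(M_n^{p-1})$, the upper bound follows from (3) and Jensen's inequality. By Hölder's inequality and Proposition 1,

$$\mathbb Q\big(D_n^{p-1}\big)\le\mathbb E\big(M_n(D_n^*)^{p-1}\big)\le\Big(\frac{2p}{p-1}\Big)^{p-1}\mathbb E\big(M_n^p\big).$$

With $q=p-1\in(0,1]$, the constant is $2^q(1+1/q)^q\le4$. $\square$

### 2.4 The case of a varying environment

Let $(Z_n)$ be a Galton–Watson process with $Z_0=1$, in which the individuals of generation $n-1$ have offspring numbers distributed as $L_n$. We assume only that $a_n=\mathbb E(L_n)\in(0,\infty)$. Put $A_n=a_1\cdots a_n$ and $W=\lim_nZ_n/A_n$.

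**Corollary 5.** *If*

$$\limsup_nA_n>0\qquad\text{and}\qquad\sum_{n\ge1}\frac1{a_n}\,\mathbb E\Big(L_n\min\Big(1,\frac{L_n-1}{A_n}\Big)\Big)<\infty, \tag{5}$$

*then $\mathbb E(W)=1$. Otherwise $W=0$ a.s.*

For a fixed supercritical offspring law, (5) reduces to $\mathbb E(L\log^+L)<\infty$. Without the truncation at $1$, the series is the second moment series, which decides the question under the regularity assumption of [20].

**Proof:** Take as type of an individual its generation, with $h(n)=1/A_n$ and $A_0=1$, and add a cemetery type of zero mass. Then $\eta_n=n$, and $\varphi(n-1)$ is the $n$-th term of the series in (5). Apply Corollary 3. $\square$

**Remark.** Here is an example which falls between the two classical tests. Fix $\beta\in(0,1)$ and $c>0$. Take $A_n=(1+n/n_0)^{1/\beta}$, with $n_0$ so large that every $a_n\le2$. Let $Y$ be an integer variable with $\mathbb P(Y\ge k)=k^{-\beta}$ for $k\geq 1$, and put
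$$Y_n=1+\min\big(Y,\lceil A_n/\log^c(n+1)\rceil\big).$$
Define $\mathbb P(L_n=k)=a_n\mathbb P(Y_n=k)/k$ for $k\ge2$, the remaining probability being put at $0$. Under $\mathbb Q$, both $m(\xi_n)$ and $\Delta(\xi_n)$ tend to zero. The $n$-th term in (5) is of order $n^{-1}(\log n)^{-c(1-\beta)}$, so $W$ vanishes exactly when $c(1-\beta)\le1$.

## 3 Spatial discretization and multiplicative chaos

We now let random weights act on a given measure. Section 3.1 treats cascades with arbitrary independent weights. Section 3.2 gives a test for Brownian upper functions, which makes the criterion explicit for identically distributed weights in Section 3.3. In Section 3.4 we pass to Gaussian fields on $\mathbb R^d$ by means of nested dyadic partitions.

### 3.1 Cascades and random potentials

Let $\mathcal T\subset\mathcal U$ be a rooted tree in which every vertex has a finite, non-zero number of children. Its boundary $\partial\mathcal T$ is the compact space of rays $x=(x_0,x_1,\ldots)$. We write $[u]$ for the set of rays through $u$, and $|x\wedge y|$ for the generation of the last common vertex of $x$ and $y$, which is infinite if $x=y$.

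Let $\sigma$ be a finite measure on $\partial\mathcal T$. Let $W_u$, $u\ne\varnothing$, be independent nonnegative variables with mean one, whose laws may depend on $u$. By martingale convergence, the measures

$$\mu_n(dx)=W_{x_1}\cdots W_{x_n}\,\sigma(dx)$$

converge weakly, almost surely, to a random measure $\mu$.

Introduce independent size-biased weights $W_u^*$, with laws $w\,\mathbb P(W_u\in dw)$. For a fixed ray $x$, put $\Pi_0=1$ and $\Pi_n=W^*_{x_1}\cdots W^*_{x_n}$. Since $\mathbb E(1/W_u^*)=\mathbb P(W_u>0)\le1$, the sequence $1/\Pi_n$ is a supermartingale, and $\Pi_n$ has a limit $\Pi_\infty\in(0,\infty]$. With the convention $0\cdot\infty=0$, we define the *random potential*

$$U(x)=\int\Pi_{|x\wedge y|}\,\sigma(dy)=\sum_{k\ge0}\Pi_k\big(\sigma[x_k]-\sigma[x_{k+1}]\big)+\Pi_\infty\,\sigma(\{x\}).$$

Changing finitely many weights does not affect the finiteness of $U(x)$, so $\mathbb P(U(x)<\infty)$ is $0$ or $1$. We call $x$ *regular* in the second case, and write $G$ for the deterministic set of regular rays.

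**Theorem 6.** *We have $\mathbb E\,\mu(dx)=\mathbf 1_G(x)\,\sigma(dx)$. Furthermore, for $1<p\le2$, the martingale $\mu_n(\partial\mathcal T)$ is bounded in $L^p$ if and only if $\int\mathbb E\big(U(x)^{p-1}\big)\sigma(dx)<\infty$.*

When $\sigma$ is a Dirac mass, the first assertion is Kakutani's dichotomy [19]. When each weight has a single non-zero value, $U$ is deterministic and is the potential appearing in [14, 23].

**Proof:** We may assume that $\sigma$ is a probability. For a fixed ray $x$, set

$$U_n(x)=\int\Pi_{\min(n,|x\wedge y|)}\,\sigma(dy)=\Pi_n\sigma[x_n]+\sum_{k<n}\Pi_k\big(\sigma[x_k]-\sigma[x_{k+1}]\big).$$

We claim that

$$U(x)\le\liminf_nU_n(x)\qquad\text{and}\qquad\mathbb P\big(\sup_nU_n(x)>\lambda\big)\le2\,\mathbb P\big(U(x)>\lambda/2\big). \tag{6}$$

The first inequality is Fatou's lemma. For the second, consider the event that $\Pi_k\ge\Pi_n/2$ for all $k\ge n$. It is independent of the first $n$ weights, and it has probability at least $1/2$ by the maximal inequality for the supermartingale $(\Pi_n/\Pi_k)_{k\geq n}$. On this event $U(x)\ge U_n(x)/2$. It remains to decompose according to the first $n$ with $U_n(x)>\lambda$.

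It follows from (6) that $\mathbb P(\sup_nU_n(x)<\infty)=\mathbf 1_G(x)$. This also shows that $G$ is Borel, since the law of $(U_0(x),\ldots,U_n(x))$ depends only on $x_n$.

We now view the cascade as a branching process. Let $P_u$ be the product of the weights of the strict ancestors of $u$, with $W_\varnothing=1$. Give $u\in\mathcal T$ the type $(u,P_u)$ and the mass $P_u\,\sigma[u]$, so that $W_u$ is drawn when $u$ reproduces. Then (1) holds, $M_{n+1}=\mu_n(\partial\mathcal T)$ and $M_\infty(u)=\mu[u]$.

By (2), under $\mathbb Q$ the tagged ray has law $\sigma$, and given that it equals $x$, the weights along it are independent and size-biased. The sequence $(D_{n+1})_{n\geq0}$ then has the law of $(U_n(x))_{n\geq0}$. Thus (4) reads $\mathbb E(\mu[u])=\sigma([u]\cap G)$ for every $u$, which is the first assertion. The second follows from Corollary 4 and (6). $\square$

Since $\Pi_n\sigma[x_n]\le U_n(x)\le\sum_{k\le n}\Pi_k\sigma[x_k]$, we also have

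$$\sum_n\Pi_n\sigma[x_n]<\infty\ \text{ a.s.}\quad\Longrightarrow\quad x\in G\quad\Longrightarrow\quad\sup_n\Pi_n\sigma[x_n]<\infty\ \text{ a.s.} \tag{7}$$

These are the two classical tests. In general they do not meet. In the rest of the paper $\log\Pi_n$ has Brownian fluctuations, and we shall see by a Cameron–Martin argument that they then do.

### 3.2 Upper functions

Let $B$ be a standard Brownian motion. A function $f:[1,\infty)\to\mathbb R$ is *upper* if almost surely $B_t\le f(t)$ for all large $t$. The functions which arise from a general measure are irregular, so the Kolmogorov–Erdős test [12] does not apply to them. For $\ell\in\mathbb N$, let $N_\ell(f)$ be the number of integers $j\ge0$ such that

$$f(t)<\sqrt{2\ell t}\quad\text{for some }t\in[e^{j/\ell},e^{(j+1)/\ell}), \tag{8}$$

and define

$$\mathcal S(f)=\sum_{\ell\ge1}N_\ell(f)\,\ell^{-1/2}e^{-\ell}.$$

**Lemma 7.** (i) *A function $f$ is upper if and only if $\mathcal S(f)<\infty$.*

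(ii) *For every $c\in\mathbb R$, $f$ is upper if and only if $t\mapsto f(t)+ct^{1/3}$ is upper.*

Part (i) is close in spirit to Wiener's test for the heat equation [13]. We give a direct proof by the usual second moment method.

**Proof:** The function $c\min(t,t^{1/3})$ has a square integrable derivative on $[0,\infty)$, so (ii) follows from the Cameron–Martin theorem.

For (i), let $\mathcal N$ be a standard normal variable, and put $p_\ell=\mathbb P(\mathcal N>\sqrt{2\ell})\asymp\ell^{-1/2}e^{-\ell}$. Let $\mathcal J$ be the set of pairs $(\ell,j)$ satisfying (8). Below, $C$ denotes absolute constants.

Suppose first that $\mathcal S(f)<\infty$. Every $N_\ell(f)$ is then finite, so $f(t)/\sqrt t\to\infty$. If $t$ is large and $B_t>f(t)$, choose $\ell\ge2$ with $\sqrt{2(\ell-1)t}\le f(t)<\sqrt{2\ell t}$, and $j$ with $t\in[e^{j/\ell},e^{(j+1)/\ell})$. Then $(\ell,j)\in\mathcal J$ and

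$$\max\{B_r:r\le e^{(j+1)/\ell}\}>\sqrt{2(\ell-1)e^{j/\ell}}.$$

Since $(\ell-1)e^{-1/\ell}\ge\ell-2$, the reflection principle bounds the probability of this event by $Cp_\ell$. By the Borel–Cantelli lemma, $f$ is upper.

Suppose now that $\mathcal S(f)=\infty$. For each $(\ell,j)\in\mathcal J$, choose a time $t$ as in (8) and consider the event $A=\{B_t>\sqrt{2\ell t}\}$. It has probability $p_\ell$ and implies $B_t>f(t)$. Take two such events $A,A'$, with times $t,t'$ and levels $\ell\ge\ell'$. Write
$$a=\sqrt{2\ell},\qquad b=\sqrt{2\ell'},\qquad\delta=|\log t-\log t'|.$$
The standard normal variables $X=B_t/\sqrt t$ and $X'=B_{t'}/\sqrt{t'}$ have correlation $\rho=e^{-\delta/2}$. Call the pair *distant* if $\rho\le1/(2\ell)$, and *close* otherwise.

For a distant pair, $2\rho a\le2/b\le b$. Writing $X'=\rho X+\sqrt{1-\rho^2}\,\mathcal N$ with $\mathcal N$ independent of $X$, we get

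$$\mathbb P(A\cap A')\le\mathbb P(X>2a)+p_\ell\,\mathbb P(\mathcal N>b-2/b)\le Cp_\ell p_{\ell'}. \tag{9}$$

For any pair, we have $(a+b)^2\ge2\ell+6\ell'$ and $(1+\rho)^{-1}\ge\frac12+\frac{1-\rho}4$. Hence

$$\mathbb P(A\cap A')\le\mathbb P(X+X'>a+b)\le C\ell^{-1/2}\exp\Big(-\frac{\ell+3\ell'}4-\frac{(1-\rho)\ell}8\Big).$$

Taking the geometric mean with the bound $\mathbb P(A\cap A')\le p_\ell$, we obtain the symmetric estimate

$$\mathbb P(A\cap A')\le C\sqrt{p_\ell p_{\ell'}}\;\kappa(A,A'),\qquad\kappa(A,A')=\exp\Big(-\frac{|\ell-\ell'|}8-\frac{(1-\rho)L}{16}\Big), \tag{10}$$

where $L=\max(\ell,\ell')$.

Fix $A$ and an arbitrary level $\ell'$. Each interval $[j/\ell',(j+1)/\ell')$ contains the logarithm of at most one chosen time of level $\ell'$. Also $1-\rho\ge\min(\delta,1)/3$, and close pairs have $\delta<2\log(2L)$. So the sum of $e^{-(1-\rho)L/16}$ over the events $A'$ of level $\ell'$ which are close to $A$ is at most

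$$C\sum_{i\ge0}e^{-i/48}+CL\log(2L)\,e^{-L/48}\le C.$$

Summing over $\ell'$ gives $\sum_{A'\text{ close to }A}\kappa(A,A')\le C$.

Consider a finite family of these events whose probabilities add up to $s$. By (9), (10) and $2\sqrt{p_\ell p_{\ell'}}\le p_\ell+p_{\ell'}$, we have $\sum_{A,A'}\mathbb P(A\cap A')\le C(s+s^2)$. By the Cauchy–Schwarz inequality, their union has probability at least $s/(C(1+s))$.

For every $T\geq1$, the events with time at most $T$ have finite total probability, because there are at most $1+\ell\log T$ of them at level $\ell$. We can therefore achieve $s\ge1$ with times larger than $T$. Thus $\mathbb P(B_t>f(t)\text{ for some }t>T)\ge1/(2C)$ for all $T$, and $f$ is not upper. $\square$

### 3.3 The case when the weights are identically distributed

We return to Section 3.1, and suppose that all the weights have the law of a variable $W$ with $\mathbb E(W|\log W|^3)<\infty$. Put
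$$H=\mathbb E(W\log W),\qquad v^2=\mathbb E\big(W(\log W-H)^2\big).$$
If $v=0$, then $\Pi_n=e^{nH}$ and the criterion of Theorem 6 is already explicit.

**Corollary 8.** *Assume $v>0$. A ray $x$ in the support of $\sigma$ is regular if and only if $\mathcal S(f_x)<\infty$, where*

$$f_x(t)=v^{-1}\big(-\log\sigma[x_{\lfloor t\rfloor}]-Ht\big).$$

**Proof:** The sequence $\log\Pi_n$ is a random walk whose steps have mean $H$, variance $v^2$ and a finite third moment. By Major's strong approximation theorem [25], it can be constructed together with $B$ so that $\log\Pi_n=nH+vB_n+o(n^{1/3})$ a.s. Therefore, almost surely and uniformly in $t\in[n,n+1)$,

$$\log\big(\Pi_n\sigma[x_n]\big)=v\big(B_t-f_x(t)\big)+o(n^{1/3}).$$

If $f_x$ is upper, so is $f_x-t^{1/3}$ by Lemma 7(ii). The series in (7) then converges, and $x$ is regular. Conversely, if $x$ is regular, (7) shows that $f_x+t^{1/3}$ is upper, and hence so is $f_x$. We conclude with Lemma 7(i). $\square$

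**Remark.** For ergodic measures on a symbolic space, the threshold is the case when the entropy equals $H$. The entropy alone does not decide this case. Take $W$ as in Corollary 8 with $H=\log4$. The uniform Bernoulli measure on four letters is destroyed, as in [18].

Now let a simple random walk on $\mathbb Z^2$ move in an independent scenery of fair bits. Let $\sigma$ be the law of the sequence of pairs (step, bit read at the new position), which is stationary and ergodic. If $r_n$ is the number of sites read during the first $n$ steps, then $\sigma[x_n]=4^{-n}2^{-r_n}$. By Dvoretzky and Erdős [11], $r_n\sim\pi n/\log n$ a.s. So $\sigma$ also has entropy $\log4$. But $f_x(t)$ is of order $t/\log t$ for $\sigma$-a.e. $x$, and therefore $\mathbb E\mu=\sigma$.

### 3.4 Gaussian multiplicative chaos

Let $\sigma$ be a finite measure on $\mathbb R^d$ with compact support $E$. Let $X_\varepsilon$, $0<\varepsilon<1$, be continuous centered Gaussian fields on $E$ such that

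$$\sup_{\varepsilon,x,y}\Big|\mathbb E\big(X_\varepsilon(x)X_\varepsilon(y)\big)+\log\max(|x-y|,\varepsilon)\Big|<\infty. \tag{11}$$

This holds for the usual approximations of a log-correlated field, for instance for circle averages of the planar Gaussian free field away from the boundary. Fix $\gamma>0$ and set

$$\mu_\varepsilon(dx)=\exp\Big(\gamma X_\varepsilon(x)-\frac{\gamma^2}2\mathbb E\big(X_\varepsilon(x)^2\big)\Big)\sigma(dx).$$

Write $\mathcal B(x,r)$ for the open ball, and define for $x\in E$

$$f_x(t)=\frac1\gamma\Big(-\log\sigma\big(\mathcal B(x,e^{-t})\big)-\frac{\gamma^2t}2\Big),\qquad G_\gamma=\{x\in E:\mathcal S(f_x)<\infty\}.$$

The functions $f_x$ are right-continuous, so it suffices to test (8) at rational times. Hence $G_\gamma$ is a Borel set.

**Theorem 9.** *The family $(\mu_\varepsilon(G_\gamma))$ is uniformly integrable, and $\mu_\varepsilon(E\setminus G_\gamma)\to0$ in probability as $\varepsilon\to0$. Consequently every limit in law $\mu$ of $\mu_\varepsilon$ as $\varepsilon\to0$ satisfies*
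$$\mathbb E\,\mu(dx)=\mathbf 1_{G_\gamma}(x)\,\sigma(dx).$$

In particular this applies to the almost sure limit when $\mu_\varepsilon$ is a martingale, as in Kahane's construction. As an illustration, suppose that for $\sigma$-a.e. $x$,

$$\sigma\big(\mathcal B(x,e^{-t})\big)\asymp\exp\Big(-\frac{\gamma^2t}2-\gamma\sqrt{c\,t\log\log t}\Big),\qquad t\to\infty.$$

The local dimension is $\gamma^2/2$ for every $c>0$, and the chaos is non-degenerate exactly when $c>2$. Envelope conditions of a different kind occur in Lacoin's work [22] on the renormalized chaos at $\gamma=\sqrt{2d}$.

We shall use Kahane's convexity inequality [16]. Let $X$ and $Y$ be centered Gaussian fields, each continuous or constant on the blocks of a finite Borel partition. Suppose that the covariance of $X$ is at most that of $Y$ on $F\times F$. Then for every convex function $\Phi$ of at most linear growth,

$$\mathbb E\,\Phi\Big(\int_Fe^{X-\mathbb E(X^2)/2}\,d\sigma\Big)\le\mathbb E\,\Phi\Big(\int_Fe^{Y-\mathbb E(Y^2)/2}\,d\sigma\Big). \tag{12}$$

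**Proof:** We first choose the nested partitions. Translate the dyadic grid by a vector $a\in[0,1)^d$. For $n\ge1$, let $Q_n(x)$ be the half-open cube of side $2^{-n}$ containing $x$, and put $Q_0(x)=\mathbb R^d$. Set

$$E_k=\big\{x\in E:\ \mathcal B(x,k^{-1}n^{-2}2^{-n})\subset Q_n(x)\text{ for all }n\ge1\big\}.$$

If $a$ is uniformly distributed, a given point of $E$ lies outside $E_k$ with probability at most $\sum_n2d/(kn^2)$. By Fubini's theorem, we can fix $a$ so that the increasing union of the sets $E_k$ has full $\sigma$-measure.

The cubes which meet $E$ form a tree $\mathcal T$, and each $x\in E$ defines a ray $(Q_n(x))_{n\geq0}$. Let $n(x,y)$ be the last generation in which $x$ and $y$ share a cube. Put

$$t_n^-=n\log2,\qquad t_n^+=n\log2+2\log(n+1).$$

For each sign, attach to the cubes of generation $n\ge1$ independent centered Gaussian variables with variance $t_n^\pm-t_{n-1}^\pm$. Let $Y_N^\pm(x)$ be the sum of the variables attached to $Q_1(x),\ldots,Q_N(x)$. Its covariance is $t^\pm_{\min(N,n(x,y))}$.

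With $n=n(x,y)$, we always have $|x-y|\le C2^{-n}$. If $x\in E_k$, we also have $|x-y|\ge e^{-t_n^+}/(2k)$, because $y\notin Q_{n+1}(x)$. Taking $N=\lfloor\log_2(1/\varepsilon)\rfloor$, we deduce from (11) that

$$\operatorname{Cov}Y_N^-\le\operatorname{Cov}X_\varepsilon+C\ \text{ on }E\times E,\qquad\operatorname{Cov}X_\varepsilon\le\operatorname{Cov}Y_N^++C_k\ \text{ on }E_k\times E_k, \tag{13}$$

with constants independent of $\varepsilon$.

For a Borel set $F\subset E$, the variables

$$M_N^\pm(F)=\int_F\exp\big(\gamma Y_N^\pm-\gamma^2t_N^\pm/2\big)\,d\sigma$$

are the total masses of a lognormal cascade acting on the image of $\sigma|_F$ in $\partial\mathcal T$. Along any ray, the size-biased products can be realized as $\Pi_n=\exp(\gamma B_{t_n^\pm}+\gamma^2t_n^\pm/2)$. We claim that, for either sign and for $\sigma$-a.e. $x\in F$,

$$\text{the ray of }x\text{ is regular for this cascade}\quad\Longleftrightarrow\quad x\in G_\gamma. \tag{14}$$

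By martingale convergence, $\sigma(F\cap Q_n(x))/\sigma(Q_n(x))\to1$ for $\sigma$-a.e. $x\in F$. Fix such a point which also lies in some $E_k$. There is then a constant $c$ such that

$$\mathcal B(x,e^{-t_n^+-c})\subset Q_n(x)\subset\mathcal B(x,e^{-t_n^-+c}),\qquad n\ge1.$$

Write

$$V(t)=\gamma B_t+\gamma^2t/2+\log\sigma\big(\mathcal B(x,e^{-t})\big)=\gamma\big(B_t-f_x(t)\big).$$

Almost surely, the oscillation of $\gamma B_t+\gamma^2t/2$ on $[t_n^--c,\,t_{n+1}^++c]$, an interval of length $O(\log n)$, is $o(n^{1/3})$. Since the mass of a ball increases with its radius, we get

$$\sup_{t\in[t_n^++c,\ t_{n+1}^++c]}V(t)-o(n^{1/3})\ \le\ \log\big(\Pi_n\,\sigma(F\cap Q_n(x))\big)\ \le\ V(t_n^--c)+o(n^{1/3}).$$

If $x\in G_\gamma$, Lemma 7 gives $V(t)\le-t^{1/3}$ for all large $t$, a.s. The right-hand bound and (7) then show that the ray is regular. If the ray is regular, the left-hand bound and (7) show that $f_x+t^{1/3}$ is upper, so $x\in G_\gamma$ by Lemma 7. This proves (14).

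Take first $F=G_\gamma\cap E_k$. By (14) and Theorem 6, the martingale $M_N^+(F)$ converges in $L^1$. Add to $Y_N^+$ an independent centered Gaussian constant with variance $C_k$. Then (12) and (13) give

$$\mathbb E\big((\mu_\varepsilon(F)-\lambda)_+\big)\le\mathbb E\big((\Lambda M_N^+(F)-\lambda)_+\big),$$

where $\Lambda$ is an independent lognormal variable with mean one, whose law does not depend on $\varepsilon$. The sequence $\Lambda M_N^+(F)$ converges in $L^1$, so the right-hand side tends to $0$ as $\lambda\to\infty$, uniformly in $N$. Thus $(\mu_\varepsilon(G_\gamma\cap E_k))$ is uniformly integrable for every $k$. Moreover $\mathbb E\mu_\varepsilon(G_\gamma\setminus E_k)=\sigma(G_\gamma\setminus E_k)$ does not depend on $\varepsilon$ and tends to $0$ as $k\to\infty$. Hence $(\mu_\varepsilon(G_\gamma))$ is uniformly integrable.

Take next $F=E\setminus G_\gamma$. By (14) and Theorem 6, $M_N^-(F)\to0$ a.s. This time we add the Gaussian constant to $X_\varepsilon$, and apply (12) with $\Phi(s)=-\min(1,s)$. For another independent lognormal variable $\Lambda'$ with a fixed law, we obtain

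$$\mathbb E\min\big(1,\Lambda'\mu_\varepsilon(F)\big)\le\mathbb E\min\big(1,M_N^-(F)\big)\longrightarrow0.$$

So $\mu_\varepsilon(E\setminus G_\gamma)\to0$ in probability.

Finally, let $g$ be continuous on $E$. The integral $\int g\,d\mu_\varepsilon$ is the sum of a uniformly integrable term with mean $\int_{G_\gamma}g\,d\sigma$ and of a term which tends to $0$ in probability. The last assertion follows. $\square$

## References

[1] L. Addario-Berry, L. Devroye and S. Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton–Watson trees. *Ann. Probab.* 41 (2013).

[2] G. Alsmeyer and A. Iksanov. A log-type moment result for perpetuities and its application to martingales in supercritical branching random walks. *Electron. J. Probab.* 14 (2009).

[3] M. André and J.-J. Duchamps. Sharp $L\log L$ condition for supercritical Galton–Watson processes with countable types. Preprint (2025).

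[4] J. Barral and X. Jin. On the action of multiplicative cascades on measures. *Int. Math. Res. Not.* (2022).

[5] I. Benjamini, R. Pemantle and Y. Peres. Martin capacity for Markov chains. *Ann. Probab.* 23 (1995).

[6] N. Berestycki. An elementary approach to Gaussian multiplicative chaos. *Electron. Commun. Probab.* 22 (2017).

[7] J. Bertoin and A. Rouault. Discretization methods for homogeneous fragmentations. *J. London Math. Soc.* 72 (2005).

[8] J. D. Biggins. Martingale convergence in the branching random walk. *J. Appl. Probab.* 14 (1977).

[9] J. D. Biggins and A. E. Kyprianou. Measure change in multitype branching. *Adv. Appl. Probab.* 36 (2004).

[10] J. C. D'Souza and J. D. Biggins. The supercritical Galton–Watson process in varying environments. *Stochastic Process. Appl.* 42 (1992).

[11] A. Dvoretzky and P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symposium* (1951).

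[12] P. Erdős. On the law of the iterated logarithm. *Ann. of Math.* 43 (1942).

[13] L. C. Evans and R. F. Gariepy. Wiener's criterion for the heat equation. *Arch. Rational Mech. Anal.* 78 (1982).

[14] A. H. Fan. *Décompositions de mesures et recouvrements aléatoires.* Publ. Math. d'Orsay 89-03 (1989).

[15] R. T. Goettge. Limit theorems for the supercritical Galton–Watson process in varying environments. *Math. Biosci.* 28 (1976).

[16] J.-P. Kahane. Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9 (1985).

[17] J.-P. Kahane. Positive martingales and random measures. *Chinese Ann. Math. Ser. B* 8 (1987).

[18] J.-P. Kahane and J. Peyrière. Sur certaines martingales de Benoit Mandelbrot. *Adv. Math.* 22 (1976).

[19] S. Kakutani. On equivalence of infinite product measures. *Ann. of Math.* 49 (1948).

[20] G. Kersting. A unifying approach to branching processes in a varying environment. *J. Appl. Probab.* 57 (2020).

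[21] H. Kesten and B. P. Stigum. A limit theorem for multidimensional Galton–Watson processes. *Ann. Math. Statist.* 37 (1966).

[22] H. Lacoin. Critical Gaussian multiplicative chaos for singular measures. *Stochastic Process. Appl.* (2024).

[23] R. Lyons. Random walks, capacity and percolation on trees. *Ann. Probab.* 20 (1992).

[24] R. Lyons, R. Pemantle and Y. Peres. Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. *Ann. Probab.* 23 (1995).

[25] P. Major. The approximation of partial sums of independent RV's. *Z. Wahrsch. Verw. Gebiete* 35 (1976).

[26] P. Olofsson. Size-biased branching population measures and the multi-type $x\log x$ condition. *Bernoulli* 15 (2009).

[27] E. C. Waymire and S. C. Williams. A cascade decomposition theory with applications to Markov and exchangeable cascades. *Trans. Amer. Math. Soc.* 348 (1996).
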